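\documentclass{amsart}
\usepackage{amssymb}
\newcommand\RR{\mathbb R}
\newcommand\Cx{\mathbb C}
\newcommand\ZZ{\mathbb Z}
\newcommand\im{\operatorname{Im}}
\newcommand\re{\operatorname{Re}}
\newcommand\Ran{\operatorname{Ran}}
\newcommand\ad{\operatorname{ad}}
\newcommand\Diff{\mathrm{Diff}}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cD{\mathcal D}
\newcommand\cH{\mathcal H}
\newcommand\cN{\mathcal N}
\newcommand\cT{\mathcal T}
\newcommand\bC{\mathbf C}
\newcommand\bF{\mathbf F}
\newcommand\bG{\mathbf G}
\newcommand\bK{\mathbf K}
\newcommand\bL{\mathbf L}
\newcommand\bP{\mathbf P}
\newcommand\bS{\mathbf S}
\newcommand\bT{\mathbf T}
\newcommand\fD{\mathfrak D}
\newcommand\fI{\mathfrak I}
\newcommand\fM{\mathfrak M}
\newcommand\fR{\mathfrak R}
\newcommand\sP{\mathsf P}
\newcommand\sv{\mathsf v}
\newcommand\sw{\mathsf w}
\newcommand\vt{\vartheta}
\newtheorem{lemma}{Lemma}[section]
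\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\begin{document}

\title[The resolvent on asymptotically symmetric spaces]{Meromorphic continuation and high energy estimates on asymptotically symmetric spaces of rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We continue the resolvent of the Laplacian through the continuous spectrum on manifolds asymptotic to any noncompact rank one symmetric space, and we prove the optimal non-trapping estimate in every strip. The continuation is new for quaternionic and octonionic ends. The estimate needs no evenness and allows logarithmic terms, so it applies to general asymptotically complex hyperbolic metrics and to the Bergman and Cheng--Yau metrics. In fact it holds for ends built on an arbitrary filtered boundary. The proof prolongs the scalar equation to a system which is damped at infinity.
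\end{abstract}

\maketitle

\section{Introduction}

This paper treats the resolvent of the Laplacian on complete manifolds which are asymptotic to a real, complex, quaternionic or octonionic hyperbolic space. For all four types we prove that it continues meromorphically to the complement of a discrete set, and that it is $O(|\sigma|^{-1})$ at high energy in every strip if no geodesic is trapped. The second result does not use the symmetry of the model.

We first describe the metrics. Let $\bar X$ be a compact connected manifold with boundary $Y$ and interior $X$. Fix a boundary defining function $x$ and an identification of the collar $\{x\le1\}$ with $[0,1]_x\times Y$. Suppose that
$$
TY=V_1\oplus\dots\oplus V_k,
$$
where brackets of sections of $V_i$ and $V_j$ lie in $\bigoplus_{l\le i+j}V_l$. Given metrics $\gamma_j$ on $V_j$, put
$$
g_0=\frac{dx^2}{x^2}+\sum_{j=1}^k\frac{\gamma_j}{x^{2j}},\qquad Q=\sum_{j=1}^k j\operatorname{rank}V_j .
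$$
Let $\cA$ be the space of smooth functions on $(0,1]\times Y$ with an expansion
\begin{equation}\label{eq:phg}
\sum_{j\ge1}\sum_{l=0}^{l_j}c_{jl}(y)\,x^j(\log x)^l,\qquad c_{jl}\in C^\infty(Y),
\end{equation}
as $x\to0$, which may be differentiated term by term. We call a Riemannian metric $g$ on $X$ \emph{graded of step $k$} if the components of $g-g_0$ lie in $\cA$. Here components are taken with respect to $x\partial_x$ and the fields $x^jE$, with $E$ a section of $V_j$. We say that $g$ is of \emph{Damek--Ricci type} if $k\le2$ and, for each $\tau\in V_2^*$, the skew map $J_\tau$ of $V_1$ defined by $\gamma_1(J_\tau E,E')=\tau([E,E'])$ satisfies
$$
J_\tau^2=-4|\tau|^2 .
$$
This condition holds for the noncompact rank one symmetric spaces, scaled to have maximal curvature $-1$. It therefore holds for the asymptotically symmetric metrics of Biquard \cite{Bi} whenever they have an expansion \eqref{eq:phg}. Up to a constant factor, the class also contains all asymptotically complex hyperbolic metrics in the sense of \cite{EMM,GSB}, and the Bergman and Cheng--Yau metrics of strictly pseudoconvex domains; see Remark~\ref{rem:examples}.

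In the real case, $k=1$, the resolvent was continued by Mazzeo and Melrose \cite{MM}. Guillarmou \cite{Gu} showed that essential singularities can occur unless the metric is even in $x$. High energy estimates in strips were proved by Melrose, S\'a Barreto and Vasy \cite{MSV} near hyperbolic space, and by Vasy \cite{Va} for all even non-trapping metrics; for metrics which need not be even see \cite{CH,Wa}. In the complex case the continuation is due to Epstein, Melrose and Mendoza \cite{EMM}; see also Guillarmou and S\'a Barreto \cite{GSB}. Quan \cite{Qu} has given a complex hyperbolic version of Vasy's construction, and Cunningham \cite{Cu} uses it to obtain spectral gaps for convex cocompact quotients. Vasy's construction extends the operator across $Y$ smoothly in $x^2$, so it presupposes an even metric without logarithms.

For quaternionic and octonionic ends there is a Fredholm theory away from the continuous spectrum \cite{Bi,BM}. As far as we know, continuation through the spectrum was available only for locally homogeneous metrics, such as convex cocompact quotients \cite{BO} and Damek--Ricci spaces \cite{MW}. The estimates of \cite{CV,IS} allow much more general ends, but they stop at the real axis.

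Below $\Delta_g\ge0$, and `meromorphic' always means that the polar parts have finite rank. The metric is \emph{non-trapping} if no complete geodesic stays in a compact subset of $X$.

\begin{thm*}(Theorem~\ref{thm:main} is the complete version.)
Let $g$ be a graded metric, and let
$$
R(\sigma)=\big(\Delta_g-Q^2/4-\sigma^2\big)^{-1},\qquad\im\sigma>Q/2 .
$$
If $g$ is of Damek--Ricci type, then $R(\sigma):C_c^\infty(X)\to L^2_{\mathrm{loc}}(X)$ continues meromorphically to $\Cx\setminus\{-ij/2:j=1,2,\dots\}$.

If $g$ is non-trapping, of any step, and $0<C_0<c$, then $R(\sigma)$ continues holomorphically to $\im\sigma>-C_0$, $|\re\sigma|\gg1$, and there
$$
\|x^cR(\sigma)x^c\|_{L^2(dg)\to L^2(dg)}\le C|\sigma|^{-1}.
$$
\end{thm*}

We also bound the weighted resolvent by the cutoff resolvent for arbitrary trapping, and we obtain resonance expansions of waves in the non-trapping case.

The method is as follows. Write a solution as $x^{Q/2-i\sigma}v$, and let $P$ be the conjugated operator. If $v$ is outgoing, its tangential derivatives of high weight, measured in $g$, decay like $x^N$. So does a suitably corrected normal derivative. We collect finitely many of these derivatives, together with $x^Nv$, in a column $\bG v$. We then prove an exact identity of differential operators,
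$$
(P+h\bC)\bG=\bF P,\qquad h\sim|\sigma|^{-1}.
$$
At infinity $\bC$ is a damping of strength proportional to $N$. The new system can therefore be inverted on an ordinary weighted Sobolev space for $\im\sigma>-N/2$, and one component of its solution is the continued resolvent. At bounded energy the same quantities satisfy a Fredholm estimate.

Several ingredients have a history. Conjugating by the outgoing power, and imposing the outgoing condition as regularity above a threshold which grows with the depth of the strip, is a technique of \cite{Va}; it rests on Melrose's radial estimates \cite{Me}. Commuting an equation with a family of generators to obtain a closed system is the test module argument of \cite{HMV}. The gain of damping under commutation is the red-shift effect, as used in \cite{DR,War}. Radiation conditions built from a Riccati equation, and identities like that in Case~A below, appear in \cite{IS}. Lemma~\ref{lem:model} uses the factorization of the Morse oscillator \cite{IH}. The analytic tools that we quote are
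\begin{enumerate}
\item the pseudodifferential calculus on manifolds of bounded geometry;
\item the Rockland theorem on a closed filtered manifold, which is needed only at bounded energy.
\end{enumerate}

Section~\ref{sec:notation} fixes notation. Section~\ref{sec:spaces} constructs the system, and Section~\ref{sec:microlocal} proves the estimates for it. Section~\ref{sec:results} returns to the Laplacian.

\section{Notation}\label{sec:notation}

Choose finitely many vector fields $E_i$ on $Y$, with $E_i$ a section of $V_{d_i}$, such that $\sum_{d_i=j}E_i\otimes E_i$ is the dual metric of $\gamma_j$. Let $dy$ be the density of $\sum\gamma_j$, and take adjoints on $Y$ with respect to it. Put
$$
r=-\log x,\quad\theta=x\partial_x,\quad\vt=h\theta,\quad Z_i=x^{d_i}E_i,\quad\Delta_j=\sum_{d_i=j}E_i^*E_i .
$$
A word $\alpha=(i_1,\dots,i_l)$ has length $|\alpha|=l$ and weight $d(\alpha)=d_{i_1}+\dots+d_{i_l}$. We write $(hE)^\alpha=hE_{i_1}\cdots hE_{i_l}$. Let $\Diff^j$ be the $C^\infty(Y)$-span of the $(hE)^\alpha$ with $d(\alpha)\le j$.

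Throughout, $c>0$ is fixed, $N=2c$, $m=\lceil N\rceil$ and $z=h\sigma$. There are two regimes:
\begin{itemize}
\item \emph{classical}: $h=1$ and $\sigma\in\Cx\setminus\{-ij/2:j\in\ZZ,\ 1\le j\le N\}$;
\item \emph{semiclassical}: $0<h\le1$ and $|z-1|<1/2$.
\end{itemize}
All coefficients may depend on $h$, and holomorphically on $z$. Their bounds are uniform in the semiclassical regime and locally uniform in the classical one.

Let $\cB$ be the algebra of functions on $(0,1]\times Y$ which remain bounded under repeated application of $\theta$ and the $E_i$. For $t\ge0$, let $\cT^t$ consist of the finite sums of operators
$$
b\,x^{\max(t,d(\alpha))}(hE)^\alpha,\qquad b\in\cB .
$$
Put $\cT=\cT^0$, $\cT^+=\bigcup_{\epsilon>0}\cT^\epsilon$ and $x^+\cT^t=\bigcup_{\epsilon>0}x^\epsilon\cT^t$. Moving a coefficient through $(hE)^\alpha$, or exchanging two adjacent letters, costs $h$ times a combination of shorter words of weight at most $d(\alpha)$. Hence
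\begin{equation}\label{eq:rules}
\cT^t\cT^{t'}\subset\cT^{t+t'},\qquad[\cT^t,\cT^{t'}]\subset h\cT^{t+t'},\qquad[\theta,\cT^t]\subset\cT^t .
\end{equation}
Let $\cD$ be the algebra generated by $\cT$ and $\vt$. We use the same letter for the semiclassical differential operators on $X$ which have this form on the collar. Products of spaces denote linear spans. By \eqref{eq:rules}, $\cD\cT^t$ is a two-sided ideal of $\cD$, and so is
$$
\cN=\cD\cT^++h\cD .
$$

The metric $g$ has bounded geometry, and $\theta$, $Z_i$ are bounded with all covariant derivatives. To see this, take the exponential coordinates of a frame adapted to the $V_j$, centered at any $y_0\in Y$, and give weight $j$ to the coordinates belonging to $V_j$. A section of $V_j$ then has weighted order at least $-j$ \cite{CP}. Dividing $x$ by $x_0$, and the coordinates of weight $j$ by $x_0^j$, gives uniform charts at the points $(x_0,y_0)$.

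We write $\Psi_h^l$ for the semiclassical pseudodifferential operators of order $l$ which satisfy uniform estimates in these charts and have kernels supported within a bounded distance of the diagonal. Composition, Sobolev boundedness, elliptic estimates and G\aa rding's inequality for positive definite matrix symbols hold as usual \cite{Sh,Zw}. Operators in $\cD$ belong to this calculus. Conjugation by $x^a$, with $a$ in a bounded subset of $\Cx$, preserves $\Psi_h^l$ and principal symbols. We set
$$
L^2=L^2(X,x^Qdg),\qquad H^s_h=x^{-Q/2}H^s_h(X,g),
$$
and drop the subscript when $h=1$. On the collar, $x^Qdg$ is comparable to $dx\,dy/x$.

Finally, $R(\sigma)$ is the Fourier--Laplace transform of the wave propagator, and $|dr|_g$ is bounded. Finite propagation speed therefore gives the standard Combes--Thomas statement: if $\im\sigma$ exceeds a constant depending on $c$, then
\begin{equation}\label{eq:CT}
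R(\sigma)\text{ inverts }\ \Delta_g-Q^2/4-\sigma^2:x^{\pm c}H^{s+2}(X,g)\to x^{\pm c}H^s(X,g).
\end{equation}

\section{Graded spaces}\label{sec:spaces}

\subsection{From the Laplacian to a damped system}

Let
$$
P=h^2x^{i\sigma-Q/2}\big(\Delta_g-Q^2/4-\sigma^2\big)x^{Q/2-i\sigma}\in\cD .
$$
We have $\Delta_{g_0}=-\theta^2+Q\theta+\sum Z_i^*Z_i$. So on the collar $P=\nu\tilde P$, where $\nu=|dr|_g^2\in1+\cA$ and
\begin{equation}\label{eq:P}
\tilde P=-\vt^2+(2iz+B)\vt+A .
\end{equation}
Here $B$ and $A-h^2\sum Z_i^*Z_i$ are combinations, with coefficients in $\cA$, of the $(hZ)^\alpha$ with $|\alpha|\le1$ and $|\alpha|\le2$ respectively.

\begin{lemma}\label{lem:factor}
There are $\Lambda\in\cT^+$ and $W\in\cT^N$ such that
$$
\tilde P=D'D+W,\qquad D=\vt-\Lambda,\quad D'=2iz-\vt+B-\Lambda .
$$
If $N<1$ then $\Lambda=0$.
\end{lemma}

\begin{proof}
For any $\Lambda\in\cT$ the identity holds with
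$$
W=A-(h\ad\theta-2iz)\Lambda+(B-\Lambda)\Lambda .
$$
For an integer $j\ge1$, let $\cT_{[j]}$ consist of the finite sums $x^j\sum_l(\log x)^lT_l$ with $T_0\in\Diff^j$ and $T_l\in\Diff^{j-1}$ for $l\ge1$. Then $\cT_{[i]}\cT_{[j]}\subset\cT_{[i+j]}$, and $\cT_{[j]}\subset\cT^t$ for $t<j$. By \eqref{eq:phg},
$$
A=\sum_{1\le j\le N}A_j+A',\quad B=\sum_{1\le j\le N}B_j+B',\qquad A_j,B_j\in\cT_{[j]},\quad A',B'\in\cT^N .
$$
On $\cT_{[j]}$ the map $\ad\theta-j$ lowers the degree in $\log x$. In both regimes $hj-2iz\ne0$ for $1\le j\le N$, and in the semiclassical one $|hj-2iz|>1$. So a finite Neumann series solves
\begin{equation}\label{eq:recursion}
(h\ad\theta-2iz)\Lambda_j=A_j+\sum_{0<i<j}(B_i-\Lambda_i)\Lambda_{j-i}
\end{equation}
for $\Lambda_j\in\cT_{[j]}$, successively for $1\le j\le N$. With $\Lambda=\sum\Lambda_j$ we get
\begin{equation}\label{eq:W}
W=A'+B'\Lambda+\sum_{i+j>N}(B_i-\Lambda_i)\Lambda_j ,
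\end{equation}
which lies in $\cT^N$.
\end{proof}

For $|\alpha|\le m$ put
$$
G_\alpha=x^{n_\alpha}(hE)^\alpha,\qquad n_\alpha=\max(N,d(\alpha)).
$$
A word of length $m$ has weight at least $N$. So an element of $\cT^N$ made of words of length at most $m+l$ can be written as $\sum T_\alpha G_\alpha$, with $T_\alpha\in\cT$ of order at most $l$. In particular $\cT^N=\sum\cT G_\alpha$.

Fix a cutoff $\chi(x)$ which equals $1$ for $x\le1/2$ and $0$ for $x\ge3/4$. Let $\bG$ be the column of operators on $X$ with the three blocks
$$
\bG=\big(\chi D;\ (\chi G_\alpha)_{0<|\alpha|\le m};\ x^N\big).
$$
We write $\bG=(\chi D;\bG')$. Every compactly supported operator in $\cD$ is a left multiple of the last entry. This lets us absorb the errors made when an identity on the collar is cut off.

\begin{prop}\label{prop:damped}
There are a square matrix $\bC$ and a column $\bF$, with entries in $\cD$, such that $(P+h\bC)\bG=\bF P$ on $X$. In $x<1/2$, relative to the splitting $(\chi D;\bG')$ and modulo matrices with entries in $\cN$,
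\begin{equation}\label{eq:C}
\bC\equiv-\begin{pmatrix}N(2iz-\vt)&*\\0&2iz\operatorname{diag}(n_\alpha)\end{pmatrix}.
\end{equation}
\end{prop}

\begin{proof}
We first work on the collar. Since $[\theta,G_\alpha]=n_\alpha G_\alpha$,
\begin{equation}\label{eq:comm}
[\tilde P,G_\alpha]=hn_\alpha(2iz-2\vt+hn_\alpha+B)G_\alpha+[B,G_\alpha]\vt+[A,G_\alpha].
\end{equation}
The operators $B$ and $A+\sum(hZ_i)^2$ lie in $x^+\cT$, so their commutators with $G_\alpha$ lie in $hx^+\cT^N$. Next, with $T=[Z_i,G_\alpha]\in\cT^N$,
$$
h^{-1}[(hZ_i)^2,G_\alpha]=2hZ_iT-h[Z_i,T]\in\cN\cT^N .
$$
Finally,
$$
\vt G_\alpha=G_\alpha D+G_\alpha\Lambda+hn_\alpha G_\alpha\in\cN D+\cN\cT^N .
$$
Inserting these in \eqref{eq:comm} gives
\begin{equation}\label{eq:rowG}
h^{-1}[\tilde P,G_\alpha]-2izn_\alpha G_\alpha\in\cN D+\sum_\beta\cN G_\beta .
\end{equation}

For the first row, write $[\tilde P,D]=[D',D]D+[W,D]$. By \eqref{eq:rules},
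$$
[D',D]=[B-2\Lambda,D]\in h\cT^+,\qquad[W,D]\in h\cT^N .
$$
Also $(2iz-\vt)D=\tilde P-W-(B-\Lambda)D$. Hence
\begin{equation}\label{eq:rowD}
h^{-1}[\tilde P,D]-N(2iz-\vt)D\in\cN D+\sum_\beta\cT G_\beta+\cD\tilde P .
\end{equation}

For $G\in\cD$ we have $h^{-1}[P,G]\in\nu h^{-1}[\tilde P,G]+\cD P$, and $\nu-1\in\cN$. So \eqref{eq:rowG} and \eqref{eq:rowD} give an identity $h^{-1}[P,\bG]+\bC\bG=\bF_1P$ in $x<1/2$, with $\bC$ as in \eqref{eq:C}. Multiply $\bC$ and $\bF_1$ by $\chi$, and absorb the compactly supported error in the last column of $\bC$. The identity then holds on $X$. Take $\bF=\bG+h\bF_1$.
\end{proof}

The matrix $\bC$ may have high order. The next identity removes this difficulty.

\begin{prop}\label{prop:smooth}
For any $M$ there are a matrix $\bK\in\Psi_h^{-M}$ and a column $\bF'$ of pseudodifferential operators, both holomorphic in $z$, with
$$
\bG=\bK\bG+\bF'P .
$$
In the semiclassical regime one can arrange that the principal symbol of $\bK$ is the identity on any prescribed set $\{|\xi|_g\le C\}$.
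\end{prop}

\begin{proof}
We construct a matrix $\bL$ over $\cD$, upper triangular with respect to the three blocks, such that the entries of $\bL\bG$ lie in $\cD P$. The last row is $(x^NPx^{-N})x^N=x^NP$.

In \eqref{eq:comm}, $[B,G_\alpha]$ and $[A,G_\alpha]$ are elements of $\cT^N$ made of words of length at most $m$ and $m+1$ respectively. So on the collar $PG_\alpha+\sum L_{\alpha\beta}G_\beta\in\cD P$, with $L_{\alpha\beta}$ of order at most one. These are the middle rows.

For the first row, divide by $D'$ as a polynomial in $\vt$. This gives $P^m=L_1D'+T'+T''$, where $L_1\in\cD$, $T'\in\cT$ has order less than $m$, and $T''\in\cT^N$. Then
$$
(P^m-T')D=L_1(\tilde P-W)+T''D\in\cD P+\sum_\beta\cD G_\beta .
$$
Now cut off the lower order and off-diagonal terms in the first two block rows, and absorb the errors in the last column. The diagonal blocks of the resulting matrix $\bL$ have the scalar leading symbols $|\xi|_g^{2m}$, $|\xi|_g^2$ and $|\xi|_g^2$.

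Let $\bL_0$ be the diagonal matrix which quantizes the inverses of these symbols, cut off to vanish for $|\xi|_g\le C$. Then $\bK_0=I-\bL_0\bL$ is block upper triangular, and its diagonal blocks have order $-1$. Each term in a power of $\bK_0$ has at most two off-diagonal factors. So $\bK=\bK_0^j$ has order $-M$ when $j$ is large. The identity $I-\bK=(I+\dots+\bK_0^{j-1})\bL_0\bL$ finishes the proof.
\end{proof}

\subsection{Dynamics on the characteristic set}

At $z=1$ the semiclassical principal symbol of $P$ is $p=|\zeta|_g^2-1$, where $\zeta=\xi+dr$. In terms of $\zeta$, the flow of $H_p$ on $\Sigma=\{p=0\}$ is the geodesic flow at speed two. Put
$$
\rho=\langle\zeta,dr\rangle_g=\tfrac12H_pr,\qquad\eta_i=\zeta(Z_i).
$$
For $g_0$ we have $p=\rho^2+|\eta|^2-1$ and $H_p\rho=2\sum d_i\eta_i^2$. Let $o(1)$ denote a function on $\Sigma$ which tends to zero uniformly as $x\to0$. Then for $g$,
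\begin{equation}\label{eq:convex}
\rho^2+|\eta|^2=1+o(1),\qquad H_p\rho\ge2|\eta|^2+o(1)\qquad\text{on }\Sigma .
\end{equation}
On $\Sigma$ the symbol of $\vt$ is $i(1-\rho)+o(1)$, and the symbol of an element of $\cN$ is $O(|\eta|)+o(1)$.

\begin{lemma}\label{lem:escape}
Let $g$ be non-trapping, $0\le\Gamma\in C_c^\infty(X)$ and $\delta>0$. Then there is a real $\varphi_1\in C_c^\infty(T^*X)$ with $H_p\varphi_1\ge\Gamma-\delta$ on $\Sigma$.
\end{lemma}

\begin{proof}
By \eqref{eq:convex}, $r$ has no local maximum along a geodesic at a point where $x$ is small. So for small $x_1$, each geodesic meets $\{x\ge x_1\}$ in an interval of time. These intervals have bounded length, since otherwise a limit of the geodesics, centered at the midpoints, would be trapped. Hence $T^{-1}\int_0^T\Gamma\circ e^{tH_p}\,dt\le\delta$ on $\Sigma$ for large $T$. Near $\Sigma$ take
$$
\varphi_1=-\int_0^T(1-t/T)\,\Gamma\circ e^{tH_p}\,dt .
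$$
Then $H_p\varphi_1$ is $\Gamma$ minus that average.
\end{proof}

\subsection{The model in step two}

In this subsection $h=1$, $k\le2$, $N$ is a multiple of $4$, and $2i\sigma\notin\ZZ$. We replace $x^2\Delta_1$ and $x^4\Delta_2$ by commuting variables.

Let $\fR=\Cx[t_1,t_2]$, with $\deg t_1=2$ and $\deg t_2=4$. Let $\fI$ be the ideal spanned by the monomials of degree at least $N$. Let $\fD$ be generated by $\fR$ and $\theta$, with $[\theta,q]=(\deg q)q$ for homogeneous $q$. Put
$$
\sP_n=-(\theta-n)(\theta-2i\sigma)+t_1+t_2 .
$$
Apply \eqref{eq:recursion} and \eqref{eq:W} with $A=t_1+t_2$ and $B=0$. In place of $\Lambda$ and $W$ they give $\lambda=\sum\lambda_j\in\fR$, with no constant term, and $\omega\in\fI$. The left module $\fM=\fD/\fD\sP_0$ is free over $\fR$ with basis $\sv=[1]$, $\sw=(\theta-\lambda)\sv$, and
\begin{equation}\label{eq:module}
\theta\sv=\lambda\sv+\sw,\qquad\theta\sw=(2i\sigma-\lambda)\sw+\omega\sv .
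\end{equation}
Thus $\fM'=\fI\sv\oplus\fR\sw$ is a $\fD$-submodule. Finally, put
$$
\ell_j=4j+2-2i\sigma\ne0,\qquad\kappa_j=\ell_j^2t_2-t_1^2,\qquad\kappa=\prod_{0\le j<N/4}\kappa_j .
$$

\begin{lemma}\label{lem:model}
There is $\psi\in\fM'$ such that
$$
\sP_N\psi=0,\qquad\kappa\sv\in\fD\psi,\qquad\sw\in\fR\psi+\fI\sv+\fI\sw .
$$
\end{lemma}

\begin{proof}
Let $a_j^-=\ell_j(\theta-4j)-t_1$ and $a_j^+=\ell_j(\theta-2i\sigma)+t_1$. Using $\theta t_1=t_1(\theta+2)$, one finds
$$
a_j^+a_j^-=\kappa_j-\ell_j^2\sP_{4j},\qquad(a_j^--4\ell_j)a_j^+=\kappa_j-\ell_j^2\sP_{4j+4}.
$$
Also $(a_j^--4\ell_j)\kappa_j=\kappa_ja_j^-$. Define $\psi_0=\sv$ and $\psi_{j+1}=a_j^-\psi_j$. If $\sP_{4j}\psi_j=0$, the first identity gives $a_j^+\psi_{j+1}=\kappa_j\psi_j$. Applying $a_j^--4\ell_j$ then gives $\sP_{4j+4}\psi_{j+1}=0$. So $\psi=\psi_{N/4}$ satisfies $\sP_N\psi=0$. Since $\kappa_j\fD=\fD\kappa_j$, we also get $\kappa\sv\in\fD\psi$.

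On $\fM/\fM'\simeq\fR/\fI$ the operator $\sP_N$ is triangular with respect to degree. Its diagonal entries are $-(j-N)(j-2i\sigma)$ with $0\le j<N$, and these are nonzero. Hence $\psi\in\fM'$.

Write $\psi=q_0\sv+q_1\sw$, with $q_0\in\fI$. Modulo $t_1\fM+t_2\fM$, equation \eqref{eq:module} reads $\theta\sv=\sw$, $\theta\sw=2i\sigma\sw$. Therefore
$$
q_1(0)=\prod_{0\le j<N/4}\ell_j\prod_{0<j<N/4}(2i\sigma-4j)\ne0 .
$$
So $q_1$ is invertible modulo $\fI$, which proves the last claim.
\end{proof}

We now compare the model with $\tilde P$. For $q\in\fR$, define $\hat q\in\cT$ by the linear substitution $t_1^it_2^j\mapsto(x^2\Delta_1)^i(x^4\Delta_2)^j$. Every vector field on $Y$ lies in $\Diff^2$, so $[\Delta_1,\Delta_2]\in\Diff^5$. For homogeneous $q$ and $q'$ this gives
\begin{equation}\label{eq:hat}
\hat q\,\hat q'-\widehat{qq'}\in x^j\Diff^{j-1},\qquad j=\deg qq' .
\end{equation}
Let $\cT'_{[j]}\subset\cT_{[j]}$ be the subspace where $T_0\in\Diff^{j-1}$ as well. It is preserved by $\ad\theta$, and a product with a primed factor is primed. By \eqref{eq:P}, $A_j$ and $B_j$ agree with their model values modulo $\cT'_{[j]}$. Moreover $A',B'\in x^+\cT^N$, because $N\ge4$. Induction in \eqref{eq:recursion} now gives $\Lambda_j-\hat\lambda_j\in\cT'_{[j]}$. Since $\cT'_{[j]}\subset x^+\cT^{j-1}$, we conclude from \eqref{eq:W} that
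\begin{equation}\label{eq:compare}
\Lambda-\hat\lambda\in x^+\cT,\qquad W-\hat\omega\in x^+\cT^N .
\end{equation}

\section{Microlocal analysis}\label{sec:microlocal}

\subsection{A hypoelliptic estimate on the boundary}

In the classical regime we consider two cases.
\begin{itemize}
\item \emph{Case A.} The step is arbitrary, $c<1/2$, and $\Omega=\{\im\sigma>-c\}$.
\item \emph{Case B.} Here $k\le2$ and $N=2c$ is a multiple of $4$. If $g$ is of Damek--Ricci type, $\Omega=\{\im\sigma>-c\}\setminus\frac i2\ZZ$. Otherwise $\Omega$ is either component of $\{\im\sigma>-c\}\setminus i\RR$.
\end{itemize}

In Case B we use the Rockland theorem. The osculating group at $y\in Y$ is the simply connected group with Lie algebra $V_{1,y}\oplus V_{2,y}$. Here $V_{2,y}$ is central, and the bracket on $V_{1,y}$ is the $V_2$-component of the bracket of vector fields. The words of weight $N$ in an operator $T\in\Diff^N$ define an element $T_y$ of the enveloping algebra. Suppose that $\pi(T_y)$ is injective on smooth vectors, for every $y$ and every nontrivial irreducible unitary representation $\pi$. Then $T$ has a left parametrix of order $-N$ in the filtered calculus \cite[Theorem~A]{DH}. Operators of order zero in that calculus are bounded on $L^2(Y)$, so
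\begin{equation}\label{eq:rockland}
\sum_{d(\alpha)\le N}\|E^\alpha f\|_{L^2(Y)}\le C\big(\|Tf\|_{L^2(Y)}+\|f\|_{L^2(Y)}\big).
\end{equation}

\begin{lemma}\label{lem:rockland}
In Case B, \eqref{eq:rockland} holds for $T=x^{-N}\hat\kappa$ and each $\sigma\in\Omega$.
\end{lemma}

\begin{proof}
In an irreducible representation $V_{2,y}$ acts by $i\tau$ for some $\tau\in V_{2,y}^*$. So $\pi(T_y)$ is the product of the factors $\ell_j^2|\tau|^2-\pi(\Delta_1)^2$, and $\pi(\Delta_1)$ is symmetric.

If $\tau=0$, then $\pi$ is a nontrivial character and $\pi(\Delta_1)>0$. If $\tau\ne0$ and $\sigma\notin i\RR$, then $\ell_j^2\notin[0,\infty)$, so each factor is injective. If $\tau\ne0$ and $J_\tau^2=-4|\tau|^2$, then $\pi(\Delta_1)$ is a sum of harmonic oscillators $-\partial_t^2+4|\tau|^2t^2$. Its eigenvalues lie in $2|\tau|\ZZ$, whereas $\ell_j\notin2\ZZ$.
\end{proof}

\subsection{Global estimates at fixed energy}\label{sub:fixed}

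Let $h=1$, $\sigma\in\Omega$ and $a=c+i\sigma$, so that $\re a<N$. Let $\cH_\sigma$ be the Hilbert space of pairs $(v,w)$ of distributions on $X$ with
$$
U:=(w;\bG'v)\in x^aH^s .
$$
Here $s$ is a large number depending only on $N$. By Lemma~\ref{lem:factor}, $P=\bP_1\bG$ for a row $\bP_1$ over $\cD$ such that $\bP_1U=\nu(D'w+Wv)$ in $x<1/2$. Take $\bK$ of order $-1$ from Proposition~\ref{prop:smooth}, and define
$$
\bS(\sigma)(v,w)=\big(U-\bK U,\ \bP_1U,\ \bG'(\chi Dv-w)\big)\in x^a(H^s\oplus L^2\oplus L^2).
$$
This map is bounded, because $\cT^ND\subset\cD\cT^N$. The column $\bG'$ is independent of $\sigma$ and commutes with functions of $x$. So multiplication by $x^{-i\sigma}$ turns $\bS(\sigma)$ into a holomorphic family between fixed Hilbert spaces.

\begin{prop}\label{prop:fredholm}
In Cases A and B, $\bS(\sigma)$ has closed range and finite dimensional kernel for every $\sigma\in\Omega$.
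\end{prop}

\begin{proof}
Take a sequence $(v,w)$, whose index we suppress, such that $(v,w)\to0$ weakly and $\bS(v,w)\to0$ in norm. It suffices to show that $U\to0$ in $x^aH^s$.

Call a sequence \emph{null}, written $\approx0$, if it tends to zero in $x^aH^{-M}$ for some $M$. Null sequences form a $\cD$-module. It is enough to prove that $U\approx0$. Indeed, interpolation then gives $U\to0$ in $x^aH^{s-1}$. Hence $\bK U\to0$ in $x^aH^s$, and so does $U$.

By Rellich's lemma, $x^\epsilon TU\approx0$ for $\epsilon>0$ and $T\in\cD$. We may therefore multiply $v$ and $w$ by a cutoff in $x$ and assume that they are supported in $x<1/2$. We have
\begin{gather}
Tv\approx0\quad(T\in x^+\cT^N),\qquad Tw\approx0\quad(T\in x^+\cT),\label{eq:null}\\
D'w+Wv\approx0,\qquad T(Dv-w)\approx0\quad(T\in\cT^N).\label{eq:system}
\end{gather}
Only finitely many expressions enter the $L^2$ estimates below, and for large $s$ they are all bounded in $x^aH^2$. Those which are null thus tend to zero in $x^aL^2$. We use the inner product of $L^2(x^{-2\re a}\,dx\,dy/x)$, for which
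\begin{equation}\label{eq:hardy}
\re\langle\theta f,f\rangle=(\re a)\|f\|^2 .
\end{equation}

\emph{Words of low weight.} Let $G=x^NE^\alpha$ with $d(\alpha)<N$. Then $G\in x^\epsilon\cT^{N-\epsilon}$ for small $\epsilon>0$, so $G\in x^+\cT$ and $G\Lambda\in x^+\cT^N$. Hence
$$
(\theta-N)Gv=G\theta v\approx Gw+G\Lambda v\approx0 .
$$
Since $\re a<N$, equation \eqref{eq:hardy} gives
\begin{equation}\label{eq:low}
x^NE^\alpha v\approx0\qquad\text{if }d(\alpha)<N .
\end{equation}

\emph{Case A.} Now $\Lambda=0$, $W=A$ and $A-\sum Z_i^*Z_i\in x^+\cT^N$. The components of $U$ are $w$, $v_i=Z_iv$ and $x^Nv$. By \eqref{eq:null} and \eqref{eq:system},
$$
(2i\sigma-\theta)w+\sum Z_i^*v_i\approx0,\qquad(\theta-d_i)v_i-Z_iw\approx0 .
$$
Pair these with $w$ and $v_i$ respectively, and add the real parts. The terms containing $Z_i$ cancel, and \eqref{eq:hardy} gives
$$
(c+\im\sigma)\|w\|^2+\sum(d_i-\re a)\|v_i\|^2\to0 .
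$$
All the coefficients are positive, since $\re a<N<1$. Together with \eqref{eq:low} this proves $U\approx0$.

\emph{Case B.} Define a linear map $\Phi$ from $\fM'$ to sequences modulo null sequences by
$$
\Phi(q_0\sv+q_1\sw)=\hat q_0v+\hat q_1w,\qquad q_0\in\fI,\ q_1\in\fR .
$$
By \eqref{eq:null} and \eqref{eq:low}, an operator in $x^j\Diff^{j-1}$ takes $w$ to a null sequence, and it does the same to $v$ if $j\ge N$. So \eqref{eq:hat} gives $\Phi q=\hat q\Phi$ for $q\in\fR$. By \eqref{eq:compare}, \eqref{eq:null} and \eqref{eq:system},
$$
\hat q_0\theta v\approx\hat q_0(\hat\lambda v+w),\qquad\theta w\approx(2i\sigma-\hat\lambda)w+\hat\omega v .
$$
Comparing with \eqref{eq:module}, we get $\Phi\theta=\theta\Phi$.

Let $\psi=q_0\sv+q_1\sw$ be as in Lemma~\ref{lem:model}, and put $f=\hat q_0v+\hat q_1w$. Then $\hat\sP_Nf\approx0$, where $\hat\sP_N$ is $\sP_N$ with $t_j$ replaced by $\hat t_j$. Now
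$$
x^{-a}\hat\sP_Nx^a=\big(-\theta^2+x^2\Delta_1+x^4\Delta_2\big)+(c-i\sigma)^2 .
$$
The operator in parentheses is symmetric and nonnegative on $L^2(dx\,dy/x)$. Also $(c-i\sigma)^2\notin(-\infty,0]$, because $c+\im\sigma>0$. So the numerical range stays away from zero, and $f\approx0$. That is, $\Phi(\psi)=0$.

Since $\kappa\sv\in\fD\psi$, it follows that $\hat\kappa v\approx0$. Apply Lemma~\ref{lem:rockland} to $x^Nv$ on each level set of $x$, and integrate. With \eqref{eq:low}, this gives $x^NE^\alpha v\approx0$ whenever $d(\alpha)\le N$.

These operators generate $\cT^N$ as a left $\cT$-module. Indeed, modulo shorter words of no greater weight, any word can be rearranged so that its letters of weight one come first. As $N$ is even, such a word of weight at least $N$ ends in a word of weight exactly $N$. Hence $Tv\approx0$ for all $T\in\cT^N$. By \eqref{eq:system}, also $Tw\approx TDv\approx0$.

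Thus $\Phi$ vanishes on $\fR\psi+\fI\sv+\fI\sw$, which contains $\sw$. So $w\approx0$, and $U\approx0$.
\end{proof}

The family $\bS$ is overdetermined. We use the following form of analytic Fredholm theory.

\begin{lemma}\label{lem:analytic}
Let $\bS(\sigma):\cH_1\to\cH_2$ and $\bT(\sigma):\cH_3\to\cH_2$ be holomorphic families of bounded operators between Hilbert spaces, on a connected open set $\Omega$. Suppose that each $\bS(\sigma)$ has closed range and finite dimensional kernel. Suppose also that on some nonempty open subset
\begin{equation}\label{eq:good}
\bS\text{ is injective and }\Ran\bT\subset\Ran\bS .
\end{equation}
Then $\bS^{-1}\bT$ continues meromorphically to $\Omega$.
\end{lemma}

\begin{proof}
Given $\sigma_1\in\Omega$, split $\cH_1$ and $\cH_2$ using the kernel and range of $\bS(\sigma_1)$. On a disc about $\sigma_1$, holomorphic row and column operations bring $\bS$ to the form $I\oplus q(\sigma)$, where $q(\sigma)$ is defined on a space $\Cx^d$.

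Suppose that the disc meets an open set where \eqref{eq:good} holds. Then there is a bounded linear map $l$ into $\Cx^d$ with $\det lq\not\equiv0$. From $(lq)^{-1}l$ we obtain a meromorphic left inverse $\bS^-$ of $\bS$ on the disc. The identity $\bS\bS^-\bT=\bT$ holds on an open set, hence on the disc. So \eqref{eq:good} holds on the disc off a discrete set, and there $\bS^{-1}\bT=\bS^-\bT$.

Chains of such discs reach every point of $\Omega$. The local solutions agree by injectivity.
\end{proof}

\subsection{Semiclassical estimates}\label{sub:semi}

Fix $0<C_0<c$ and a large constant $C_1$. Let
$$
\Omega_h=\{|\re\sigma-h^{-1}|<1,\ -C_0<\im\sigma<C_1\},\qquad a=c+i(\sigma-h^{-1}).
$$
On $\Omega_h$ the exponent $a$ is bounded and $z=1+O(h)$. Choose $\bK$ in Proposition~\ref{prop:smooth} so that $\bC\bK\in\Psi_h^0$ and the symbol of $\bK$ is the identity near $\Sigma$. Put
$$
\bP(\sigma)=x^{-a}(P+h\bC\bK)x^a,\qquad\bF''=x^{-a}(\bF-h\bC\bF')x^a .
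$$
Propositions~\ref{prop:damped} and~\ref{prop:smooth} give
\begin{equation}\label{eq:intertwine}
\bP\,x^{-a}\bG=\bF''x^{-a}P .
\end{equation}

\begin{lemma}\label{lem:commutator}
Let $\bP'$ be a square matrix in $\Psi_h^2$ which equals a quantization of the scalar symbol $p$ modulo $h\Psi_h^1$. Let $\mu$ be the principal symbol of $(\bP'-\bP'^*)/2ih$. Suppose that $\varphi$ is a real function, bounded with all derivatives on $\{|\zeta|_g\le2\}$, and that $\mu-H_p\varphi\le-\delta<0$ on $\Sigma$. Then for each $s$ and small $h$, the map $\bP':H_h^{s+2}\to H_h^s$ has an inverse of norm $O(h^{-1})$.
\end{lemma}

\begin{proof}
Let $B_0$ be a self-adjoint quantization of a real scalar symbol which is supported in $|\zeta|_g\le2$ and equals $e^{-2\varphi}$ on $|\zeta|_g\le3/2$. On $\Sigma$, the symbol of $T=(B_0\bP'-\bP'^*B_0)/2ih$ is $e^{-2\varphi}(\mu-H_p\varphi)$, which is uniformly negative definite. So for large $C$ the symbol of $C\bP'^*\bP'-T$ is at least a positive multiple of $\langle\xi\rangle^4$. G\aa rding's inequality gives
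$$
\|U\|_{H_h^2}^2\le C\big(\|\bP'U\|^2+h^{-1}\|\bP'U\|\,\|U\|\big),
$$
and hence $\|U\|_{H_h^2}\le Ch^{-1}\|\bP'U\|$.

For $\bP'^*$ use $e^{2\varphi}$ instead. The corresponding symbol is $-e^{2\varphi}(\mu-H_p\varphi)$, which is positive definite, so the same estimate follows. This proves the case $s=0$. Elliptic regularity, duality and interpolation give the other values of $s$.
\end{proof}

\begin{prop}\label{prop:semi}
Fix $s$ and a sufficiently large $C_1$. There is $0\le\Gamma\in C_c^\infty(X)$ such that, for small $h$, the following maps $H_h^{s+2}\to H_h^s$ have inverses of norm $O(h^{-1})$:
\begin{enumerate}
\item $\bP(\sigma)-ih\Gamma$, for $\sigma\in\Omega_h$;
\item $\bP(\sigma)$, for $\sigma\in\Omega_h$ with $\im\sigma>C_1-1$;
\item $\bP(\sigma)$, for all $\sigma\in\Omega_h$, if $g$ is non-trapping.
\end{enumerate}
In every case $\bP(\sigma)^{-1}$ is meromorphic on $\Omega_h$.
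\end{prop}

\begin{proof}
The operator $\tilde\Delta=x^{-Q/2}(\Delta_g-Q^2/4)x^{Q/2}$ is symmetric on $L^2$, and
$$
x^{-a}Px^a=e^{cr-ir/h}\,h^2(\tilde\Delta-\sigma^2)\,e^{-cr+ir/h}.
$$
So on $\Sigma$ the symbol $\mu$ belonging to $\bP$ is
$$
\mu=2c\rho-2\im\sigma+(\mathbf c-\mathbf c^*)/2i,
$$
where $\mathbf c$ is the principal symbol of $\bC$ at $z=1$. It is bounded on $\Sigma$ independently of $C_1$. Lemma~\ref{lem:commutator} with $\varphi=0$ proves (ii).

Put $5\delta=2(c-C_0)$. After conjugating by a constant matrix $\operatorname{diag}(\epsilon,I)$, we may assume that the symbol of the block $*$ in \eqref{eq:C} has norm at most $\delta$ on $\Sigma$. The diagonal entries in \eqref{eq:C} contribute $-N(1+\rho)+o(1)$ and $-2n_\alpha$ to $\mu$. Both are at most $-2c(1+\rho)+o(1)$. The entries in $\cN$ contribute $O(|\eta|)+o(1)$. Therefore, for some $C_2>0$,
$$
\mu\le-2(c+\im\sigma)+\delta+C|\eta|+o(1)\le-3\delta+C_2|\eta|^2+o(1).
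$$
By \eqref{eq:convex}, $\mu-C_2H_p\rho\le-2\delta$ for small $x$. So there is $0\le\Gamma\in C_c^\infty(X)$ with
$$
\mu-H_p(C_2\rho)\le\Gamma-2\delta\qquad\text{on }\Sigma .
$$
Now Lemma~\ref{lem:commutator} with $\varphi=C_2\rho$ gives (i). With $\varphi=C_2\rho+\varphi_1$, where $\varphi_1$ comes from Lemma~\ref{lem:escape}, it gives (iii).

Since $\Gamma:H_h^{s+2}\to H_h^s$ is compact, the last claim follows from (i), (ii) and the analytic Fredholm theorem.
\end{proof}

\section{Results for the Laplacian}\label{sec:results}

We now translate these estimates into statements about $R(\sigma)$. For smooth metrics with real or complex hyperbolic ends, the continuation in part (i) is that of \cite{MM,Gu,EMM,GSB}. The proof given here does not use those papers.

\begin{thm}\label{thm:main}
Let $g$ be a graded metric of step $k$.
\begin{enumerate}
\item The resolvent $R(\sigma):C_c^\infty(X)\to L^2_{\mathrm{loc}}(X)$ continues meromorphically to $\im\sigma>-1/2$. If $k\le2$, it continues to $\Cx\setminus(-i)[1/2,\infty)$. If $g$ is of Damek--Ricci type, it continues to $\Cx\setminus\{-ij/2:j=1,2,\dots\}$.
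\item Let $0<C_0<c$. There are $\sigma_0$, $C$ and $\chi_0\in C_c^\infty(X)$ such that $x^cR(\sigma)x^c$ continues meromorphically, as a family of operators on $L^2(X,dg)$, to
$$
\im\sigma>-C_0,\qquad|\re\sigma|>\sigma_0 .
$$
Away from its poles in this region,
$$
\|x^cR(\sigma)x^c\|\le C\big(|\sigma|^{-1}+\|\chi_0R(\sigma)\chi_0\|\big).
$$
\item If $g$ is non-trapping, then for large $\sigma_0$ there are no poles in that region, and $\|x^cR(\sigma)x^c\|\le C|\sigma|^{-1}$ there.
\end{enumerate}
\end{thm}

\begin{proof}
For (i) we use the notation of Subsection~\ref{sub:fixed}. For $f\in x^aH^{s'}$, with $s'$ large, put $\bT f=(\bF'f,f,0)$. We check \eqref{eq:good} for $\sigma\in\Omega$ with $\im\sigma$ large.

By \eqref{eq:CT} there is $v\in x^aH^{s'}$ with $Pv=f$. Then $(v,\chi Dv)\in\cH_\sigma$, and $\bS(v,\chi Dv)=\bT f$ by Proposition~\ref{prop:smooth}. If instead $\bS(v,w)=0$, then $w=\chi Dv$, so $Pv=\bP_1U=0$. Since $x^{Q/2-i\sigma}v\in x^{-c}H^s(X,g)$, statement \eqref{eq:CT} gives $v=0$.

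By Proposition~\ref{prop:fredholm} and Lemma~\ref{lem:analytic}, the map $f\mapsto v$ continues meromorphically to $\Omega$, and so does $R(\sigma)$. Let $c\to1/2$ in Case~A and $c\to\infty$ in Case~B. The continuations agree, because each component of an intersection of two domains $\Omega$ contains points with arbitrarily large $\im\sigma$. This proves (i).

For (ii) and (iii), complex conjugation reduces us to $\re\sigma>0$, and the spectral theorem handles $\im\sigma\ge1$. We use the notation of Subsection~\ref{sub:semi}, with $C_1$ so large that \eqref{eq:CT} holds for $\im\sigma>C_1-1$. Let $J=x^{i/h-Q/2}$, which is unitary from $L^2(dg)$ to $L^2$. Let $\Pi$ take the last entry of a column.

Suppose first that $\sigma\in\Omega_h$, $\im\sigma>C_1-1$ and $f\in C_c^\infty(X)$. Put
$$
u=R(\sigma)x^cf,\qquad U=x^{-a}\bG\,x^{i\sigma-Q/2}u .
$$
By \eqref{eq:CT}, $U$ lies in every $H^s_h$. Moreover $\Pi U=Jx^cu$, and \eqref{eq:intertwine} gives $\bP U=h^2\bF''Jf$. Hence
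\begin{equation}\label{eq:formula}
x^cR(\sigma)x^c=h^2J^{-1}\Pi\,\bP(\sigma)^{-1}\bF''J .
\end{equation}
Let $M$ exceed the orders of $\bG$ and $\bF''$. By Proposition~\ref{prop:semi}, $f\mapsto U$ continues meromorphically to $\Omega_h$ as a map $L^2(dg)\to H_h^{-M}$. The relation between $U$ and $u$ persists under continuation, and so does the equation
$$
(x^{N-a}Px^{a-N})\Pi U=h^2x^NJf .
$$
The operator here is elliptic at fiber infinity. So \eqref{eq:formula} is meromorphic on $L^2(dg)$, and
$$
\|x^cu\|\le C\big(h^2\|f\|+\|U\|_{H_h^{-M}}\big).
$$
The continuations on overlapping rectangles $\Omega_h$ agree, since they agree near the upper edges.

If $g$ is non-trapping, Proposition~\ref{prop:semi}(iii) gives $\|U\|_{H_h^{-M}}\le Ch\|f\|$. This proves (iii).

In general, take $\chi_0$ real and equal to $1$ near the support of $\Gamma$. Proposition~\ref{prop:semi}(i) gives $\|U\|_{H_h^{-M}}\le C(h\|f\|+\|\Gamma U\|_{H_h^{-M}})$. Hence
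$$
\|x^cR(\sigma)x^cf\|\le C\big(h\|f\|+\|\chi_0R(\sigma)x^cf\|\big).
$$
Replacing $f$ by $x^{-c}\chi_0f$ yields $\|x^cR\chi_0\|\le C(h+\|\chi_0R\chi_0\|)$. The kernel of $R(\sigma)$ is symmetric, so $\|\chi_0Rx^c\|=\|x^cR\chi_0\|$. This proves (ii).
\end{proof}

\begin{cor}
Let $g$ be a non-trapping graded metric and let $\delta>0$. Unless $g$ is of Damek--Ricci type, assume $\delta<1/2$. Suppose that $R(\sigma)$ has no singularity on $\im\sigma=-\delta$. For $f\in C_c^\infty(X)$, let $u$ solve
$$
(\partial_t^2+\Delta_g-Q^2/4)u=0,\qquad u(0)=0,\quad\partial_tu(0)=f .
$$
Then, in $L^2_{\mathrm{loc}}(X)$ as $t\to\infty$,
$$
u(t)=\frac1{2\pi}\oint e^{-i\sigma t}R(\sigma)f\,d\sigma+O(e^{-\delta t}).
$$
The contour is a bounded clockwise loop in $\im\sigma>-\delta$ which encloses all the singularities there. For $\delta<1/2$ the integral is a finite sum of residues.
\end{cor}

\begin{proof}
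For $t>0$, $u(t)$ is the same integral taken over the line $\im\sigma=Q/2+1$. By Theorem~\ref{thm:main}(iii),
$$
R(\sigma)f=\sigma^{-2}\big(R(\sigma)(\Delta_g-Q^2/4)f-f\big)=O(|\sigma|^{-2})
$$
for $\im\sigma\ge-\delta$ and large $|\re\sigma|$. Shift the contour to $\im\sigma=-\delta$.
\end{proof}

\begin{rem}\label{rem:examples}
We verify the complex examples named in the introduction. By \cite[Section~3]{GSB}, an asymptotically complex hyperbolic metric has a product decomposition in which it equals
$$
\frac{4\,dx^2+d\Theta(\cdot,J\cdot)}{x^2}+\frac{\Theta^2}{x^4}
$$
up to a tensor whose components are smooth and vanish at $Y$. Here $\Theta$ is a contact form and $J$ is a compatible complex structure on $\ker\Theta$. Divide the metric by $4$, and take $V_1=\ker\Theta$ and $V_2$ the Reeb line. Then $\tau=\Theta/2$ is a unit covector and $J_\tau=\pm2J$. So the metric is of Damek--Ricci type.

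Now let $\varrho>0$ be a defining function of a smoothly bounded strictly pseudoconvex domain. Near the boundary, a multiple of the K\"ahler metric with potential $-\log\varrho$ is of the above kind, once $\varrho^{1/2}$ is adjoined to the smooth structure \cite{EMM}. By Fefferman \cite{Fe} and Lee and Melrose \cite{LM}, multiples of the Bergman and Cheng--Yau metrics have potentials $-\log\varrho+u$ with $u\in C^\infty(Y)+\cA$. The fields $\theta$ and $Z_i$ map this space into $\cA$, and the complex structure preserves their span over the smooth functions. Hence $i\partial\bar\partial u$ has components in $\cA$, and Theorem~\ref{thm:main} applies to both metrics.
\end{rem}

\begin{rem}
Some exceptional set is unavoidable in Theorem~\ref{thm:main}(i), already for real and complex ends \cite{Gu,GSB}. We make no claim about the nature of the singularities at the points $-ij/2$. For $k\ge3$ we do not obtain a continuation below $\im\sigma=-1/2$ at bounded energy, since Lemma~\ref{lem:model} is special to step two.
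\end{rem}

\begin{thebibliography}{99}

\bibitem{Bi} O. Biquard, \emph{M\'etriques d'Einstein asymptotiquement sym\'etriques}, Ast\'erisque 265 (2000).

\bibitem{BM} O. Biquard and R. Mazzeo, \emph{A nonlinear Poisson transform for Einstein metrics on product spaces}, J. Eur. Math. Soc. 13 (2011).

\bibitem{BO} U. Bunke and M. Olbrich, \emph{The spectrum of Kleinian manifolds}, J. Funct. Anal. 172 (2000).

\bibitem{CV} F. Cardoso and G. Vodev, \emph{Uniform estimates of the resolvent of the Laplace--Beltrami operator on infinite volume Riemannian manifolds. II}, Ann. Henri Poincar\'e 3 (2002).

\bibitem{CH} X. Chen and A. Hassell, \emph{Resolvent and spectral measure on non-trapping asymptotically hyperbolic manifolds I}, Comm. Partial Differential Equations 41 (2016).

\bibitem{CP} W. Choi and R. Ponge, \emph{Privileged coordinates and nilpotent approximation of Carnot manifolds, I}, J. Dyn. Control Syst. 25 (2019).

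\bibitem{Cu} T. Cunningham, \emph{Microlocal analysis and spectral gap for complex hyperbolic manifolds}, arXiv:2609.28853.

\bibitem{DR} M. Dafermos and I. Rodnianski, \emph{Lectures on black holes and linear waves}, arXiv:0811.0354.

\bibitem{DH} S. Dave and S. Haller, \emph{Graded hypoellipticity of BGG sequences}, Ann. Global Anal. Geom. 62 (2022); arXiv:1705.01659.

\bibitem{EMM} C. Epstein, R. Melrose and G. Mendoza, \emph{Resolvent of the Laplacian on strictly pseudoconvex domains}, Acta Math. 167 (1991).

\bibitem{Fe} C. Fefferman, \emph{The Bergman kernel and biholomorphic mappings of pseudoconvex domains}, Invent. Math. 26 (1974).

\bibitem{Gu} C. Guillarmou, \emph{Meromorphic properties of the resolvent on asymptotically hyperbolic manifolds}, Duke Math. J. 129 (2005).

\bibitem{GSB} C. Guillarmou and A. S\'a Barreto, \emph{Scattering and inverse scattering on ACH manifolds}, J. Reine Angew. Math. 622 (2008).

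\bibitem{HMV} A. Hassell, R. Melrose and A. Vasy, \emph{Spectral and scattering theory for symbolic potentials of order zero}, Adv. Math. 181 (2004).

\bibitem{IH} L. Infeld and T. Hull, \emph{The factorization method}, Rev. Modern Phys. 23 (1951).

\bibitem{IS} K. Ito and E. Skibsted, \emph{Stationary scattering theory on manifolds, I}, arXiv:1602.07488.

\bibitem{LM} J. Lee and R. Melrose, \emph{Boundary behaviour of the complex Monge--Amp\`ere equation}, Acta Math. 148 (1982).

\bibitem{MM} R. Mazzeo and R. Melrose, \emph{Meromorphic extension of the resolvent on complete spaces with asymptotically constant negative curvature}, J. Funct. Anal. 75 (1987).

\bibitem{Me} R. Melrose, \emph{Spectral and scattering theory for the Laplacian on asymptotically Euclidian spaces}, in Spectral and Scattering Theory (Sanda, 1992), Dekker, 1994.

\bibitem{MSV} R. Melrose, A. S\'a Barreto and A. Vasy, \emph{Analytic continuation and semiclassical resolvent estimates on asymptotically hyperbolic spaces}, Comm. Partial Differential Equations 39 (2014).

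\bibitem{MW} R. Miatello and C. Will, \emph{The residues of the resolvent on Damek--Ricci spaces}, Proc. Amer. Math. Soc. 128 (2000).

\bibitem{Qu} H. Quan, \emph{Microlocal analysis of asymptotically complex hyperbolic manifolds and their conformal contact boundaries}, Ph.D. thesis, University of Illinois at Urbana-Champaign, 2021.

\bibitem{Sh} M. Shubin, \emph{Spectral theory of elliptic operators on noncompact manifolds}, Ast\'erisque 207 (1992).

\bibitem{Va} A. Vasy, \emph{Microlocal analysis of asymptotically hyperbolic spaces and high energy resolvent estimates}, in Inside Out II, MSRI Publ. 60; arXiv:1104.1376.

\bibitem{Wa} Y. Wang, \emph{Sharp resolvent estimates on non-positively curved asymptotically hyperbolic manifolds}, arXiv:1912.12251.

\bibitem{War} C. Warnick, \emph{On quasinormal modes of asymptotically anti-de Sitter black holes}, Comm. Math. Phys. 333 (2015).

\bibitem{Zw} M. Zworski, \emph{Semiclassical Analysis}, Amer. Math. Soc., 2012.

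\end{thebibliography}

\end{document}
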